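\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\vt}{\mathrm{v}_{\mathrm{tet}}}
\newcommand{\fsl}{\mathfrak{sl}}

\begin{document}
\title{\bf Quantum $\fsl_3$ invariants of the figure-eight knot, hyperbolic volume and discrete Fourier transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $\fsl_3$ Volume Conjecture for the figure-eight knot. Its quantum $\fsl_3$ invariant, colored by the Steinberg weight $(N-1)\rho$ and evaluated at $q=e^{2\pi\sqrt{-1}/N},$ grows exponentially at four times the rate of the Kashaev invariant. This is the rate given by the volume of the principal $\mathrm{SL}_3(\mathbb C)$-representation of the knot group. We obtain a complete asymptotic expansion and compute its leading coefficient. The proof starts from a trace formula for the invariants of the figure-eight knot in terms of the Lusztig and Shapovalov forms, valid for every $\fsl_n$ and every color. For $\fsl_3$ at the root of unity, the part of the inverse Lusztig form that matters is a discrete Fourier transform. This turns the invariant into a sum of squares, up to an exponentially smaller error.
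\end{abstract}

\section{Introduction}

We study the Volume Conjecture in higher rank. It predicts that the quantum $\fsl_n$ invariants of a hyperbolic knot grow exponentially, at a rate given by $\frac{n^3-n}{6}$ times the hyperbolic volume. See Conjecture \ref{VC}, and Section \ref{inv} for the definition of the invariants.

We prove the conjecture for $\fsl_3$ and the figure-eight knot $4_1,$ together with an asymptotic expansion to all orders. See Theorem \ref{main}. To our knowledge, the conjecture was not previously known for any hyperbolic knot and any $n\geqslant3.$ We do not prove it for other knots or for $n\geqslant 4.$

We also compute the $\fsl_n$ invariants of $4_1$ for all $n$ and all colors (see Theorem \ref{trace}). For $n=3$ the answer is an explicit finite sum, in which a discrete Fourier transform appears at roots of unity (see Section \ref{introDFT}).

\subsection{Volume Conjecture for the quantum $\fsl_n$ invariants}

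For a knot $K\subset S^3$ and a dominant weight $\lambda$ of $\fsl_n,$ let $J_\lambda(K;q)$ be the quantum invariant of $K$ with the $0$-framing, colored by the irreducible module of highest weight $\lambda$ and normalized to be $1$ on the unknot. Let $\rho$ be the half sum of the positive roots. The module of highest weight $(N-1)\rho$ is the Steinberg module at $q=e^{2\pi\sqrt{-1}/N},$ and we set
$$\langle K\rangle_N^{\fsl_n}=J_{(N-1)\rho}\big(K;e^{\frac{2\pi\sqrt{-1}}{N}}\big).$$

\begin{conjecture}\label{VC}
For every hyperbolic knot $K$ and every $n\geqslant 2,$
$$\lim_{N\to\infty}\frac{2\pi}{N}\log\big|\langle K\rangle_N^{\fsl_n}\big|=\frac{n^3-n}{6}\,\Vol(S^3\setminus K).$$
\end{conjecture}

For $n=2$ this is the conjecture of Kashaev\,\cite{Ka} in the form of Murakami--Murakami\,\cite{MM}. In general, the right hand side is the volume of the principal representation, that is, of the holonomy followed by the irreducible representation $\mathrm{SL}_2(\mathbb C)\to\mathrm{SL}_n(\mathbb C)$\,\cite{GTZ}. No $\mathrm{SL}_n(\mathbb C)$-representation has a larger volume\,\cite{BBI}. The cubic factor is the prediction of complex Chern-Simons theory\,\cite{DGG,GKL}. Conjecture \ref{VC} is that prediction written for the Steinberg color. We do not claim it as ours, although we know no reference that states it in exactly this form.

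For $n=2,$ the figure-eight knot is due to Ekholm (see \cite{MM}), and the leading term $3^{-1/4}N^{3/2}e^{\frac N{2\pi}\Vol(S^3\setminus 4_1)}$ of its invariant was established in \cite{AH}. See \cite{O,Mu} for other knots, and \cite{WY,Sh,MWYY} for the related conjectures on $3$-manifolds. All these results concern $\fsl_2.$ In higher rank, Kawagoe\,\cite{Kaw} and Chen--Liu--Zhu\,\cite{CLZ} considered the symmetric powers of the defining representation, and their conjecture is proved for $4_1$ in \cite{CLZ}. For those colors the limit is $\Vol(S^3\setminus K)$ for every $n,$ so they do not see the principal representation. Formulas for all $\fsl_3$ colors are known for the trefoil\,\cite{GMV}, and Harper\,\cite{Har} studied the $\fsl_3$ invariants of general knots at $q=-1.$

Our main result is the following (see Theorem \ref{main2} for the full expansion).

\begin{theorem}\label{main}
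Conjecture \ref{VC} is true for $n=3$ and $K=4_1.$ Moreover,
$$\langle 4_1\rangle_N^{\fsl_3}=\frac{N^4}{\sqrt{21}}\,e^{\frac{N}{2\pi}\cdot 4\Vol(S^3\setminus 4_1)}\Big(1+O\Big(\frac1N\Big)\Big).$$
\end{theorem}

\subsection{A trace formula for the figure-eight knot}

Let $q=v^2,$ and let $U^-=\bigoplus_\gamma U^-_\gamma$ be the negative part of the quantum group of $\fsl_n.$ Each $U^-_\gamma$ carries the Lusztig form and, for each weight $\lambda,$ the Shapovalov form. See Section \ref{forms}. Choose a basis of $U^-_\gamma$ consisting of monomials in the generators, and let $G_\gamma$ and $S_{\lambda,\gamma}$ be the Gram matrices of these forms. A bar denotes the substitution $v\mapsto v^{-1}.$

\begin{theorem}\label{trace}
For every $n\geqslant2$ and every dominant weight $\lambda$ of $\fsl_n,$
$$J_\lambda(4_1;q)=\sum_{\gamma}\Tr\Big(G_\gamma^{-1}\,S_{-\lambda-2\rho,\gamma}\,\overline{G}_\gamma^{-1}\,S_{\lambda,\gamma}\Big).$$
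Only finitely many terms of the sum are nonzero.
\end{theorem}

For $n=2$ this is Habiro's formula\,\cite{Ha}. For $n=3,$ all four matrices are computed in Proposition \ref{matrices} and (\ref{ginv}). Formulas of a different kind for the colored HOMFLY-PT polynomials of twist knots have been proposed in the physics literature; see e.g. \cite{Mo}.

\subsection{Relationship with the discrete Fourier transform}\label{introDFT}

For $\fsl_3$ and $\gamma=a\alpha_1+b\alpha_2,$ the Lusztig form pairs two natural bases by the matrix $(q^{-ij}),$ up to scaling of the rows and columns. The same two bases are dual to each other, up to sign, for the Shapovalov form at $\lambda=-\rho.$ So the problem is to invert a Vandermonde matrix. At $q=e^{2\pi\sqrt{-1}/N}$ and for $a,b\geqslant N-1,$ the entries of the inverse that contribute are exactly those of the inverse discrete Fourier transform on $\mathbb Z/N.$ With $s_k=\prod_{r=1}^k2\sin\frac{\pi r}{N},$ this gives
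\begin{equation}\label{squares}
\langle 4_1\rangle_N^{\fsl_3}=\frac1{N^2}\sum_{a,b=N-1}^{2N-2}\bigg|\sum_{j=0}^{\min\{a,b\}}e^{\frac{\pi\sqrt{-1}}Nj(b-a)}s_j^2\,s_{a-j}\,s_{b-j}\bigg|^2+\text{error term},
\end{equation}
to be compared with Kashaev's formula $\langle 4_1\rangle_N^{\fsl_2}=\sum_ks_k^2.$ After the square is expanded, each term of (\ref{squares}) has eight factors $s_k.$ Eight is also the number of tetrahedra in the $\mathrm{SL}_3$ refinement\,\cite{GTZ,DGG} of the two-tetrahedron triangulation of $S^3\setminus 4_1.$

\subsection{Outline of the proof of Theorem \ref{main}}

The strategy comes from Wong--Yang\,\cite{WY}, who build on Ohtsuki\,\cite{O}. They write their invariants as discrete Fourier transforms of products of quantum $6j$-symbols. The largest terms then lie at the polyhedra of maximal volume, in their case regular ideal octahedra. All distant terms can be discarded by absolute values, and the Poisson Summation Formula is needed only near the maximum. Here the regular ideal tetrahedron takes the place of the octahedron. The main work is to find a sum with so few quantum factorials that the estimate by absolute values is sharp.

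In Section \ref{comp} we prove Theorem \ref{trace}, reduce the Steinberg color to the weight $-\rho$ (Proposition \ref{special}) and compute the matrices for $\fsl_3.$ In Section \ref{DFT} we invert the Lusztig form and prove (\ref{squares}). The key step is Proposition \ref{Fourier}. We treat the leading Fourier coefficient, the other Fourier coefficients and the error term in Sections \ref{leading}, \ref{other} and \ref{ee}, and finish the proof in Section \ref{pf}. Section \ref{ex} contains examples.

\section{Preliminaries}

\subsection{The Lusztig and Shapovalov forms}\label{forms}

We use the conventions of \cite{Lu}. For integers $m$ and $k\geqslant0,$ let
$$\{m\}=v^m-v^{-m},\quad [m]=\frac{\{m\}}{\{1\}},\quad \{k\}!=\prod_{r=1}^k\{r\},\quad [k]!=\prod_{r=1}^k[r],\quad\qb{m}{k}=\frac{\prod_{r=0}^{k-1}\{m-r\}}{\{k\}!}.$$
Let $\alpha_1,\dots,\alpha_{n-1}$ be the simple roots, with $(\alpha_i,\alpha_i)=2.$ Weights are always integral, and we write $\lambda_i=(\lambda,\alpha_i),$ so that $\rho_i=1.$ Let $U$ be the quantum group of $\fsl_n$ over $\mathbb Q(v),$ with generators $E_i,F_i,K_i^{\pm1}$ and coproduct
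$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.$$
Let $E_i^{(k)}=E_i^k/[k]!$ and $F_i^{(k)}=F_i^k/[k]!.$ If $x$ is a vector of weight $\nu$ in a $U$-module, then (see \cite[Chapter 3]{Lu})
\begin{equation}\label{EF}
E_i^{(p)}F_i^{(k)}x=\sum_{t=0}^{\min\{p,k\}}\qb{\nu_i+p-k}{t}F_i^{(k-t)}E_i^{(p-t)}x.
\end{equation}

The subalgebra $U^-$ generated by the $F_i$ is graded by giving $F_i$ the degree $\alpha_i.$ For a degree $\gamma=\sum c_i\alpha_i,$ let $|\gamma|=\sum c_i.$ A \emph{word} is a product $F_{i_1}\cdots F_{i_k}.$ Let $\sigma$ be the linear map of $U^-$ that reverses words, and let $y\mapsto y^+$ be the algebra isomorphism $U^-\to U^+$ that sends $F_i$ to $E_i.$ The bar involution sends $v$ to $v^{-1}$ and fixes the $E_i$ and the $F_i.$

The \emph{Lusztig form} $G$ is a nondegenerate symmetric bilinear form on $U^-$ for which different degrees are orthogonal \cite[1.2.3 and 33.1.3]{Lu}. For two words $w=F_{i_1}\cdots F_{i_k}$ and $w'$ of the same degree,
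\begin{equation}\label{G}
G(w,w')=(1-v^{-2})^{-k}\sum_\pi v^{\mathrm{inv}(\pi)}.
\end{equation}
Here $\pi$ runs over the bijections from the positions of $w$ to those of $w'$ that match equal letters, and $\mathrm{inv}(\pi)$ is the sum of $(\alpha_{i_p},\alpha_{i_{p'}})$ over all $p<p'$ with $\pi(p)>\pi(p').$ For $A\subset\{1,\dots,k\},$ let $w_A$ be the corresponding subword, and let $e(A)$ be the sum of $(\alpha_{i_p},\alpha_{i_{p'}})$ over all $p<p'$ with $p\notin A$ and $p'\in A.$ Then
\begin{equation}\label{prod}
G(xy,w)=\sum_Av^{e(A)}G(x,w_A)\,G(y,w_{A^c}).
\end{equation}
Let $\overline G(x,y)=\overline{G(\bar x,\bar y)}.$ Reversing $w'$ in (\ref{G}) replaces $\mathrm{inv}(\pi)$ by $\frac{(\gamma,\gamma)}2-|\gamma|-\mathrm{inv}(\pi),$ where $\gamma$ is the degree. Hence on $U^-_\gamma,$
\begin{equation}\label{bar}
G(x,\sigma y)=\varepsilon_\gamma\,\overline G(x,y),\qquad\text{where }\ \varepsilon_\gamma=(-1)^{|\gamma|}v^{\frac{(\gamma,\gamma)}2+|\gamma|}.
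\end{equation}

For a weight $\lambda,$ let $x_\lambda$ be the highest weight vector of the Verma module, and let $x_\lambda^*$ be the functional that is $1$ on $x_\lambda$ and $0$ on the other weight spaces. The \emph{Shapovalov form} is the symmetric bilinear form
$$S_\lambda(y,y')=x_\lambda^*\big(\sigma(y)^+\,y'\,x_\lambda\big)$$
on $U^-.$ Its values on words are polynomials in the quantum integers $[m],$ so they are bar invariant. If $\lambda$ is dominant, then $S_\lambda$ can be computed in the irreducible module $V_\lambda.$ In that case it vanishes on $U^-_\gamma$ unless $\lambda-\gamma$ is a weight of $V_\lambda.$

\subsection{Quantum $\fsl_n$ invariants}\label{inv}

The quasi-$R$-matrix is $\Theta=\sum_\gamma\Theta_\gamma,$ where
\begin{equation}\label{Theta}
\Theta_\gamma=(-v)^{|\gamma|}\sum_yy\otimes(y^*)^+.
\end{equation}
Here $y$ runs over a basis of $U^-_\gamma$ and $\{y^*\}$ is the dual basis for $G.$ Its inverse is $\overline\Theta$ \cite[4.1.2 and 4.1.3]{Lu}. By (\ref{bar}), the bases $\{\varepsilon_\gamma\sigma(y)\}$ and $\{y^*\}$ are dual for $\overline G.$ Therefore
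\begin{equation}\label{Thetabar}
\overline\Theta_\gamma=v^{\frac{(\gamma,\gamma)}2}\sum_y\sigma(y)\otimes(y^*)^+.
\end{equation}

After adjoining a root of $v,$ the braiding of $V_\lambda\otimes V_\lambda$ is given on weight vectors by
$$c(x\otimes y)=v^{-(\wt\, x,\wt\, y)}\,\Theta(y\otimes x);$$
see \cite[Chapter 32]{Lu}. In the construction of Reshetikhin and Turaev\,\cite{RT}, closing the leftmost strand of a braid to the left is a partial trace in which the weight $\nu$ is counted with the factor $v^{(2\rho,\nu)}.$ Closing the rightmost strand to the right is a partial trace with the factor $v^{-(2\rho,\nu)}.$ A one-strand tangle of writhe $0$ whose closure is $K$ acts on $V_\lambda$ by the scalar $J_\lambda(K;q).$ The figure-eight knot is amphichiral, so its invariants do not depend on which crossing is assigned $c.$

\subsection{The Lobachevsky function and quantum factorials}

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,dt,$ and let $\vt=3\Lambda(\frac\pi3)=2\Lambda(\frac\pi6)$ be the volume of the regular ideal tetrahedron. Then $\Vol(S^3\setminus4_1)=2\vt.$ We use two standard facts (see \cite{Mi}).
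\begin{enumerate}
\item[(a)] On $[0,\pi]$ we have $-\Lambda(\theta)\leqslant\frac{\vt}2,$ with equality only at $\theta=\frac{5\pi}6.$ At that point $\Lambda''=\sqrt3.$
\item[(b)] If $x,y\geqslant0$ and $x+y\leqslant\pi,$ then $\Lambda(x)+\Lambda(y)-\Lambda(x+y)\leqslant\vt,$ with equality only at $x=y=\frac\pi3.$
\end{enumerate}
The expression in (b) is the volume of the ideal tetrahedron with dihedral angles $x,$ $y$ and $\pi-x-y.$

At $v=e^{\pi\sqrt{-1}/N}$ we have $\{k\}!=(\sqrt{-1})^ks_k.$ The number $s_k$ is zero for $k\geqslant N.$ For $0\leqslant k\leqslant N-1$ it is positive, and
\begin{equation}\label{reflect}
s_k\,s_{N-1-k}=s_{N-1}=N.
\end{equation}

\begin{lemma}\label{fact}
\begin{enumerate}
\item[(1)] Uniformly for $0\leqslant k\leqslant N-1,$
$$\log s_k=-\frac N\pi\Lambda\Big(\frac{\pi k}N\Big)+O(\log N).$$
\item[(2)] Let $\theta=\frac\pi N(k+\frac12).$ There are smooth functions $c_p$ such that, uniformly for $\theta$ in compact subsets of $(\frac\pi2,\pi),$ we have the asymptotic expansion
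$$\log s_k\sim\frac12\log N-\frac N\pi\Lambda(\theta)+\sum_{p\geqslant1}c_p(\theta)N^{1-2p}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by comparing the sum with the integral on the two intervals where $\log(2\sin t)$ is monotone; see also \cite[Proposition 8.2]{GL}. For (2), we have by (\ref{reflect})
$$2\log s_k=\log N+\sum_{r=N-k}^k\log\Big(2\sin\frac{\pi r}N\Big).$$
This is a midpoint sum over $[\pi-\theta,\theta],$ where $\log(2\sin t)$ is smooth and has integral $-2\Lambda(\theta).$ The Euler-Maclaurin formula gives the result.
\end{proof}

\section{Computation of the invariants}\label{comp}

In this section we prove Theorem \ref{trace}, specialize it to the Steinberg color, and make it explicit for $\fsl_3.$

\subsection{Proof of Theorem \ref{trace}}

Fix a dominant weight $\lambda$ and let $\mu=-\lambda-2\rho.$ For $Y=\sum f\otimes e$ in $U^-\otimes U^+,$ let $\langle Y\rangle_\lambda=\sum x_\lambda^*(efx_\lambda).$ The first step is the device, familiar from \cite{Ka,Y}, of removing two crossings with a highest weight vector.

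\begin{proposition}\label{double}
We have $J_\lambda(4_1;q)=\sum_\gamma\langle Y_\gamma\rangle_\lambda,$ where
$$Y_\gamma=\sum_{\alpha+\beta=\gamma}v^{(\mu,\alpha-\beta)}\,\Theta_\alpha\overline\Theta_\beta.$$
\end{proposition}

\begin{proof}
The knot $4_1$ is the closure of the braid $\sigma_2\sigma_1^{-1}\sigma_2\sigma_1^{-1},$ which has writhe $0.$ Close the first strand to the left and the third strand to the right. The resulting scalar is found by putting $x_\lambda$ into the middle factor of $V_\lambda^{\otimes3}$ and applying $x_\lambda^*$ to the middle factor of the output.

The first crossing is $c^{-1}\otimes1.$ Only the term $\overline\Theta_0$ contributes to it, because the $E_i$ kill $x_\lambda.$ The last crossing is $1\otimes c.$ Only $\Theta_0$ contributes to it, because $x_\lambda^*$ vanishes on the images of the $F_i.$ Take the term $\Theta_\alpha=f\otimes e$ at the second crossing and the term $\overline\Theta_\beta=f'\otimes e'$ at the third, with the summation signs omitted. Up to powers of $v,$ the four crossings act on weight vectors by
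\begin{multline*}
y\otimes x_\lambda\otimes z\ \mapsto\ x_\lambda\otimes y\otimes z\ \mapsto\ x_\lambda\otimes fz\otimes ey\\
\mapsto\ e'fz\otimes f'x_\lambda\otimes ey\ \mapsto\ e'fz\otimes ey\otimes f'x_\lambda.
\end{multline*}
The trace of $y\otimes z\mapsto x_\lambda^*(ey)\,e'fz\otimes f'x_\lambda$ is $x_\lambda^*(ee'ff'x_\lambda),$ and the sum of these is $\langle\Theta_\alpha\overline\Theta_\beta\rangle_\lambda.$ Only vectors with $\wt\,y=\lambda-\alpha$ and $\wt\,z=\lambda-\beta$ contribute to this trace. For them, the exponents of $v$ from the four crossings are
$$(\lambda-\alpha,\lambda),\quad-(\lambda-\alpha,\lambda-\beta),\quad(\lambda-\beta,\lambda-\alpha),\quad-(\lambda-\beta,\lambda).$$
The exponents from the two partial traces are $(2\rho,\lambda-\alpha)$ and $-(2\rho,\lambda-\beta).$ The six exponents add up to $(\mu,\alpha-\beta).$
\end{proof}

For any weight $\nu,$ define a degree preserving linear map $L_\nu$ of $U^-$ by
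$$G(L_\nu x,y)=S_\nu(x,y).$$
Its matrix on $U^-_\gamma$ is $G_\gamma^{-1}S_{\nu,\gamma}.$ The next lemma is a form of the standard commutation relations in $U$ (compare \cite[3.1.6 and 3.1.7]{Lu}).

\begin{lemma}\label{L}
We have $L_\nu(1)=1,$ and for $x\in U^-_\delta,$
\begin{equation}\label{rec}
L_\nu(F_ix)=v^{\nu_i-1-(\alpha_i,\delta)}F_i\,L_\nu(x)-v^{-\nu_i-1}L_\nu(x)\,F_i.
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be a word of degree $\delta+\alpha_i.$ For each position $p$ of $w$ that carries the letter $F_i,$ let $w^p$ be the word with that letter deleted. Let $\delta_{<p}$ and $\delta_{>p}$ be the degrees of the parts of $w$ before and after $p,$ so that $\delta_{<p}+\delta_{>p}=\delta.$ Moving $E_i$ through $w$ gives
$$S_\nu(F_ix,w)=\sum_p[\nu_i-(\alpha_i,\delta_{>p})]\,S_\nu(x,w^p)=\sum_p[\nu_i-(\alpha_i,\delta_{>p})]\,G(L_\nu x,w^p).$$
On the other hand, by (\ref{prod}), for every $u\in U^-_\delta,$
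$$G(F_iu,w)=\frac v{\{1\}}\sum_pv^{(\alpha_i,\delta_{<p})}G(u,w^p),\qquad G(uF_i,w)=\frac v{\{1\}}\sum_pv^{(\alpha_i,\delta_{>p})}G(u,w^p).$$
Taking $u=L_\nu x,$ we see that the two sides of (\ref{rec}) have the same pairing with $w.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Write $Y_\gamma=\sum_yM(y)\otimes(y^*)^+,$ where $M$ is a linear map of $U^-_\gamma.$ Thus $M(w)$ is obtained by pairing the second factor of $Y_\gamma$ with $w$ by $G.$ By (\ref{Theta}), (\ref{Thetabar}) and (\ref{prod}), for a word $w,$
$$M(w)=\sum_Av^{(\mu,\alpha-\beta)}(-v)^{|\alpha|}\,v^{\frac{(\beta,\beta)}2+e(A)}\,w_A\,\sigma(w_{A^c}),$$
where $\alpha$ and $\beta$ are the degrees of $w_A$ and $w_{A^c}.$ Let $w=F_ix$ for a word $x$ of degree $\delta.$ Splitting the sum according to whether the first position lies in $A,$ we get
$$M(F_ix)=-v^{\mu_i+1}F_i\,M(x)+v^{-\mu_i+1+(\alpha_i,\delta)}M(x)\,F_i.$$
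This is the recursion (\ref{rec}) for $\nu=\mu,$ multiplied by $-v^{2+(\alpha_i,\delta)}=\varepsilon_{\delta+\alpha_i}/\varepsilon_\delta.$ By induction, $M=\varepsilon_\gamma L_\mu$ on $U^-_\gamma.$ Hence
$$\langle Y_\gamma\rangle_\lambda=\sum_yS_\lambda\big(\varepsilon_\gamma\sigma(y^*),L_\mu y\big).$$
By (\ref{bar}), $\{\varepsilon_\gamma\sigma(y^*)\}$ is the basis dual to $\{y\}$ for $\overline G.$ So the right hand side equals $\Tr(\overline G_\gamma^{-1}S_{\lambda,\gamma}G_\gamma^{-1}S_{\mu,\gamma}).$ It vanishes unless $\lambda-\gamma$ is a weight of $V_\lambda.$ The theorem now follows from Proposition \ref{double}.
\end{proof}

\subsection{The Steinberg color}

For an arbitrary weight $\lambda,$ not necessarily dominant, let
$$T_\gamma(\lambda)=\Tr\big(G_\gamma^{-1}S_{-\lambda-2\rho,\gamma}\overline G_\gamma^{-1}S_{\lambda,\gamma}\big).$$

\begin{proposition}\label{special}
Each $T_\gamma(\lambda)$ lies in $\mathbb Q[v^{\pm1}].$ The Laurent polynomials $T_\gamma((N-1)\rho)$ and $T_\gamma(-\rho)$ take the same value at $v=e^{\pi\sqrt{-1}/N}.$
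\end{proposition}

\begin{proof}
Let $\overline L_\lambda(x)=\overline{L_\lambda(\bar x)}.$ Since $S_{\lambda,\gamma}$ is bar invariant, $T_\gamma(\lambda)$ is the trace of $L_{-\lambda-2\rho}\overline L_\lambda$ on $U^-_\gamma.$ Let $W_\gamma$ be the $\mathbb Q[v^{\pm1}]$-span of the words of degree $\gamma.$ It is finitely generated and torsion free over a principal ideal domain, so it is free, of rank $\dim U^-_\gamma.$ By (\ref{rec}), every $L_\nu$ and $\overline L_\nu$ preserves $W_\gamma.$ This proves the first statement.

Modulo $v^N+1,$ replacing $\nu$ by $\nu\pm N\rho$ changes the sign of both coefficients in (\ref{rec}). So on $W_\gamma/(v^N+1)W_\gamma$ we have
$$L_{-(N+1)\rho}=(-1)^{|\gamma|}L_{-\rho}\qquad\text{and}\qquad\overline L_{(N-1)\rho}=(-1)^{|\gamma|}\overline L_{-\rho}.$$
Since $-\lambda-2\rho=-\rho$ for $\lambda=-\rho,$ the two traces agree modulo $v^N+1.$
\end{proof}

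\subsection{The matrices for $\fsl_3$}

From now on $n=3.$ Let $\gamma=a\alpha_1+b\alpha_2.$ By the Poincar\'e-Birkhoff-Witt theorem, $\dim U^-_\gamma=\min\{a,b\}+1.$ For $0\leqslant i,j\leqslant\min\{a,b\},$ let
$$A_j=F_1^{(a-j)}F_2^{(b)}F_1^{(j)}\qquad\text{and}\qquad B_i=F_2^{(b-i)}F_1^{(a)}F_2^{(i)}.$$
These are the monomials of the string bases\,\cite{Li} for the two reduced words of the longest element of the Weyl group. Let $g$ and $h_\lambda$ be the matrices whose $(j,i)$-entries are $G(A_j,B_i)$ and $S_\lambda(A_j,B_i).$

\begin{proposition}\label{matrices}
With $e=\frac{a(a+1)}2+\frac{b(b+1)}2-ab,$ we have
\begin{equation}\label{g}
G(A_j,B_i)=v^{e}\cdot\frac{v^{bj}}{\{j\}!\{a-j\}!}\cdot q^{-ij}\cdot\frac{v^{ai}}{\{i\}!\{b-i\}!},
\end{equation}
\begin{equation}\label{h}
S_\lambda(A_j,B_i)=\qb{\lambda_1}{j}\qb{\lambda_2}{i}\qb{\lambda_1+i-j}{a-j}\qb{\lambda_2+j-i}{b-i},
\end{equation}
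and $T_\gamma(\lambda)=\Tr\big(g^{-1}\,h_{-\lambda-2\rho}\,\bar g^{-1}\,h_\lambda\big).$ In particular,
\begin{equation}\label{Tg}
T_\gamma(-\rho)=\Tr\big(g^{-1}\bar g^{-1}\big).
\end{equation}
\end{proposition}

\begin{proof}
Apply (\ref{G}) to the words $F_1^{a-j}F_2^bF_1^j$ and $F_2^{b-i}F_1^aF_2^i.$ A bijection $\pi$ consists of a permutation of the $a$ letters $F_1$ and a permutation of the $b$ letters $F_2.$ For every $\pi,$ exactly $(a-j)(b-i)+ij$ pairs of different letters are inverted. The inversions of equal letters, summed over all $\pi,$ give $v^{\frac{a(a-1)}2+\frac{b(b-1)}2}[a]![b]!.$ So the pairing of the two words is
$$(1-v^{-2})^{-a-b}\,v^{\frac{a(a-1)}2+\frac{b(b-1)}2-(a-j)(b-i)-ij}\,[a]![b]!.$$
Dividing by $[a-j]![b]![j]!\cdot[b-i]![a]![i]!$ gives (\ref{g}).

For (\ref{h}), we apply $E_2^{(i)}E_1^{(a)}E_2^{(b-i)}$ to $A_jx_\lambda,$ using (\ref{EF}) and the fact that $E_1$ commutes with $F_2$ and $E_2$ with $F_1.$ The vector $F_1^{(j)}x_\lambda$ is killed by $E_2,$ and its weight pairs with $\alpha_2$ to $\lambda_2+j.$ Hence
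$$E_2^{(b-i)}A_jx_\lambda=\qb{\lambda_2+j-i}{b-i}F_1^{(a-j)}x',\qquad\text{where }x'=F_2^{(i)}F_1^{(j)}x_\lambda.$$
The vector $x'$ is killed by $E_1^{(p)}$ for $p>j,$ and its weight pairs with $\alpha_1$ to $\lambda_1+i-2j.$ So only the term $t=a-j$ of (\ref{EF}) survives in
$$E_1^{(a)}F_1^{(a-j)}x'=\qb{\lambda_1+i-j}{a-j}E_1^{(j)}x'=\qb{\lambda_1+i-j}{a-j}\qb{\lambda_1}{j}F_2^{(i)}x_\lambda.$$
Finally $E_2^{(i)}F_2^{(i)}x_\lambda=\qb{\lambda_2}{i}x_\lambda,$ and (\ref{h}) follows.

By (\ref{g}), $g$ is a Vandermonde matrix with rescaled rows and columns, so it is invertible over $\mathbb Q(v).$ Hence both $\{A_j\}$ and $\{B_i\}$ are bases. They consist of bar invariant elements, so the matrix $P$ defined by $B_i=\sum_jA_jP_{ji}$ is bar invariant. Taking the Gram matrices in the basis $\{A_j\},$ we have $g=G_\gamma P,$ $\bar g=\overline G_\gamma P$ and $h_\lambda=S_{\lambda,\gamma}P.$ The factors $P$ cancel in the trace, which gives the formula for $T_\gamma(\lambda).$

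Now let $\lambda=-\rho.$ If $i>j,$ then $0\leqslant i-j-1<a-j,$ so the third factor of (\ref{h}) vanishes. If $j>i,$ then the fourth factor vanishes in the same way. Since $\qb{-1}{k}=(-1)^k,$ the matrix $h_{-\rho}$ is $(-1)^{a+b}$ times the identity. This proves (\ref{Tg}).
\end{proof}

\section{Relationship with the discrete Fourier transform}\label{DFT}

In this section we invert $g$ and evaluate (\ref{Tg}) at the root of unity. Let $T_{a,b}$ be the value of $T_{a\alpha_1+b\alpha_2}(-\rho)$ at $v=e^{\pi\sqrt{-1}/N}.$ By the symmetry of the Dynkin diagram, $T_{a,b}=T_{b,a}.$ The lowest weight of $V_{(N-1)\rho}$ is $(N-1)\rho-(2N-2)(\alpha_1+\alpha_2).$ So by Theorem \ref{trace} and Proposition \ref{special},
\begin{equation}\label{total}
\langle4_1\rangle_N^{\fsl_3}=\sum_{a,b=0}^{2N-2}T_{a,b}.
\end{equation}

Suppose $a\geqslant b.$ For $0\leqslant i,j\leqslant b,$ define Laurent polynomials $p_{ij}$ in $q$ by
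$$P_i(z)=\prod_{0\leqslant k\leqslant b,\ k\neq i}(z-q^{-k})=\sum_{j=0}^bp_{ij}z^j.$$

\begin{proposition}\label{Lagrange}
For $a\geqslant b,$ with $v=e^{\pi\sqrt{-1}/N},$
\begin{equation}\label{Tab}
T_{a,b}=\sum_{i,j=0}^b(-1)^{i+j}\,v^{(i-j)(2b-1-a)}\,p_{ij}\,\overline{p_{ji}}\;s_i\,s_j\,s_{a-i}\,s_{a-j}.
\end{equation}
\end{proposition}

\begin{proof}
We first work over $\mathbb Q(v).$ By Lagrange interpolation, the $(i,j)$-entry of the inverse of the matrix $(q^{-jk})_{0\leqslant j,k\leqslant b}$ is $p_{ij}/P_i(q^{-i}).$ Since $q^{-i}-q^{-k}=v^{-i-k}\{k-i\},$
$$P_i(q^{-i})=(-1)^i\,v^{-i(b-1)-\frac{b(b+1)}2}\,\{i\}!\{b-i\}!.$$
These two factorials cancel two of those in (\ref{g}), and
\begin{equation}\label{ginv}
(g^{-1})_{ij}=(-1)^i\,v^{\frac{b(b+1)}2-e+(b-1-a)i-bj}\;p_{ij}\,\{j\}!\{a-j\}!.
\end{equation}
This is a Laurent polynomial, so it can be evaluated at $v=e^{\pi\sqrt{-1}/N},$ where the bar becomes complex conjugation and $\{j\}!\{a-j\}!=(\sqrt{-1})^as_js_{a-j}.$ By (\ref{Tg}), $T_{a,b}=\sum_{i,j}(g^{-1})_{ij}\overline{(g^{-1})_{ji}},$ which is (\ref{Tab}).
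\end{proof}

Once the nodes $q^{-k}$ go all the way around the unit circle, the coefficients $p_{ij}$ that contribute to (\ref{Tab}) are multiples of the Fourier kernel $q^{ij}/N.$

\begin{proposition}\label{Fourier}
Let $v=e^{\pi\sqrt{-1}/N}$ and $N-1\leqslant b\leqslant2N-2.$ There is a complex number $\omega$ of modulus $1$ such that for all $i,j$ with $b-N+1\leqslant i,j\leqslant N-1,$
\begin{equation}\label{pij}
p_{ij}=\omega\,(-1)^i\,v^{i(1-b)}\,s_i\,s_{b-i}\cdot\frac{q^{ij}}N.
\end{equation}
As a consequence, for $N-1\leqslant a,b\leqslant2N-2,$
\begin{equation}\label{square}
T_{a,b}=\frac1{N^2}\bigg|\sum_{j=0}^{\min\{a,b\}}v^{j(b-a)}s_j^2\,s_{a-j}\,s_{b-j}\bigg|^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $R(z)=\prod_{k=0}^{b-N}(z-q^{-k}),$ a polynomial of degree $b-N+1,$ and let $u=q^{-i}.$ Since $q$ is a primitive $N$-th root of unity and $i\leqslant N-1,$
$$P_i(z)=\frac{z^N-1}{z-u}\,R(z)=R(z)\sum_{k=0}^{N-1}u^{-1-k}z^k.$$
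For $\deg R\leqslant j\leqslant N-1,$ every term of $R$ contributes to the coefficient of $z^j.$ Hence
$$p_{ij}=u^{-1-j}R(u)=q^{i(j+1)}R(q^{-i}).$$
Next,
$$R(q^{-i})=\prod_{k=0}^{b-N}v^{-i-k}\{k-i\}=\omega\,v^{-i(b-N+1)}\prod_{r=i-b+N}^{i}2\sin\frac{\pi r}N,$$
where $\omega=\prod_{k=0}^{b-N}(-\sqrt{-1}\,v^{-k})$ does not depend on $i.$ The last product equals $s_i/s_{i-b+N-1},$ which is $s_is_{b-i}/N$ by (\ref{reflect}). Since $v^N=-1,$ we obtain (\ref{pij}).

Both sides of (\ref{square}) are symmetric in $a$ and $b,$ so we may assume $a\geqslant b.$ A term of (\ref{Tab}) vanishes unless $i,j,a-i$ and $a-j$ are all at most $N-1.$ For the remaining terms we have $b-N+1\leqslant i,j\leqslant N-1,$ and (\ref{pij}) gives
$$p_{ij}\,\overline{p_{ji}}=\frac{(-1)^{i+j}}{N^2}\,v^{(i-j)(1-b)}\,s_i\,s_j\,s_{b-i}\,s_{b-j}.$$
Therefore
$$T_{a,b}=\frac1{N^2}\sum_{i,j=0}^bv^{(i-j)(b-a)}\,s_i^2\,s_j^2\,s_{a-i}\,s_{a-j}\,s_{b-i}\,s_{b-j},$$
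which is (\ref{square}).
\end{proof}

We split (\ref{total}) as
\begin{equation}\label{split}
\langle4_1\rangle_N^{\fsl_3}=I_N+\mathcal E_N,
\end{equation}
where $I_N$ is the sum of the terms with $a,b\geqslant N-1,$ and the \emph{error term} $\mathcal E_N$ is the sum of the terms with $\min\{a,b\}\leqslant N-2.$ By (\ref{square}), this is Formula (\ref{squares}).

\section{Asymptotics}

In this section we prove the following refinement of Theorem \ref{main}. Throughout, $C$ denotes a constant independent of $N,$ which may change from line to line.

\begin{theorem}\label{main2}
There are real numbers $\kappa_1,\kappa_2,\dots$ such that for every $d\geqslant1,$ as $N\to\infty,$
$$\langle4_1\rangle_N^{\fsl_3}=\frac{N^4}{\sqrt{21}}\,e^{\frac{N}{2\pi}\cdot4\Vol(S^3\setminus4_1)}\bigg(1+\sum_{p=1}^{d-1}\frac{\kappa_p}{N^p}+O\Big(\frac1{N^{d}}\Big)\bigg).$$
\end{theorem}

Note that the exponent equals $\frac{4N\vt}{\pi}.$

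\subsection{Localization at the regular ideal tetrahedra}

For $\mathbf x=(x_1,x_2,x_3,x_4),$ let $\ell_1(\mathbf x),\dots,\ell_8(\mathbf x)$ be the linear forms
$$x_1,\quad x_1,\quad x_2,\quad x_2,\quad x_3-x_1,\quad x_3-x_2,\quad x_4-x_1,\quad x_4-x_2.$$
They have no common zero other than the origin. By (\ref{square}),
\begin{equation}\label{IN}
I_N=\frac1{N^2}\sum_{\mathbf k}v^{(i-j)(b-a)}\prod_{r=1}^8s_{\ell_r(\mathbf k)},
\end{equation}
where $\mathbf k=(i,j,a,b)$ runs over the integer points with $a,b\geqslant N-1$ and $0\leqslant\ell_r(\mathbf k)\leqslant N-1$ for all $r.$ Let $k_0=\frac{5N}6-\frac12,$ and write
$$\mathbf k=(k_0,k_0,2k_0,2k_0)+\sqrt N\,\mathbf x.$$
Then $\ell_r(\mathbf k)=k_0+\sqrt N\ell_r(\mathbf x),$ and the integer points $\mathbf k$ correspond to the points $\mathbf x$ of a translate $\Gamma_N$ of the lattice $N^{-1/2}\mathbb Z^4.$ Define
$$Q(\mathbf x)=\frac{\sqrt3}2\sum_{r=1}^8\ell_r(\mathbf x)^2-\sqrt{-1}\,(x_1-x_2)(x_4-x_3).$$
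The real part of $Q$ is positive definite.

\begin{proposition}\label{local}
There are polynomials $R_0=1,R_1,R_2,\dots$ on $\mathbb R^4,$ independent of $N$ and satisfying $R_p(-\mathbf x)=(-1)^pR_p(\mathbf x),$ such that with $f_p=R_pe^{-\pi Q}$ and for every $d\geqslant1,$
$$I_N=N^4e^{\frac{4N\vt}\pi}\bigg(\sum_{p=0}^{d-1}N^{-\frac p2}\cdot\frac1{N^2}\sum_{\mathbf x\in\Gamma_N}f_p(\mathbf x)+O\big(N^{-\frac d2}\big)\bigg).$$
\end{proposition}

\begin{proof}
By (a), there is an $\eta>0$ such that $-\Lambda(\theta)\leqslant\frac{\vt}2-\eta(\theta-\frac{5\pi}6)^2$ on $[0,\pi].$ So by Lemma \ref{fact} (1), there is an $\eta'>0$ such that each term of (\ref{IN}) has modulus at most
$$N^Ce^{\frac{4N\vt}\pi-\eta'|\mathbf x|^2}.$$
There are $O(N^4)$ terms. Hence those with $|\mathbf x|>N^{1/10}$ contribute less than $e^{4N\vt/\pi}$ times any negative power of $N.$

For large $N,$ every point of $\Gamma_N$ with $|\mathbf x|\leqslant N^{1/10}$ occurs in (\ref{IN}). At such a point we apply Lemma \ref{fact} (2) to $s_{\ell_r(\mathbf k)},$ with $\theta=\frac{5\pi}6+\frac{\pi}{\sqrt N}\ell_r(\mathbf x),$ and expand in a Taylor series at $\frac{5\pi}6.$ By (a),
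$$\log s_{\ell_r(\mathbf k)}\sim\frac12\log N+\frac{N\vt}{2\pi}-\frac{\sqrt3\,\pi}2\ell_r(\mathbf x)^2+\sum_{p\geqslant1}N^{-\frac p2}\phi_p(\ell_r(\mathbf x)),$$
where $\phi_p$ is a polynomial of degree at most $p+2$ with the parity of $p.$ The phase in (\ref{IN}) is exactly $e^{\pi\sqrt{-1}(x_1-x_2)(x_4-x_3)}.$ Since $N^{-1/2}|\mathbf x|^3$ is bounded, we can exponentiate, and get
$$v^{(i-j)(b-a)}\prod_{r=1}^8s_{\ell_r(\mathbf k)}=N^4e^{\frac{4N\vt}\pi}e^{-\pi Q(\mathbf x)}\bigg(\sum_{p=0}^{d-1}N^{-\frac p2}R_p(\mathbf x)+O\Big(N^{-\frac d2}(1+|\mathbf x|)^{3d}\Big)\bigg)$$
for polynomials $R_p$ of the stated parity. The Riemann sums
$$N^{-2}\sum_{\mathbf x\in\Gamma_N}(1+|\mathbf x|)^{3d}e^{-\pi\mathrm{Re}Q(\mathbf x)}$$
are bounded, so the remainders add up to the stated error. Finally, extending the sum of each $f_p$ from $|\mathbf x|\leqslant N^{1/10}$ to all of $\Gamma_N$ changes it by less than any negative power of $N.$
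\end{proof}

Each $f_p$ is a Schwartz function. Let $\widehat f_p(\mathbf y)=\int_{\mathbb R^4}f_p(\mathbf x)e^{-2\pi\sqrt{-1}\,\mathbf x\cdot\mathbf y}d\mathbf x,$ and choose a point $\mathbf x_N$ of $\Gamma_N.$ The Poisson Summation Formula reads
\begin{equation}\label{Poisson}
\frac1{N^2}\sum_{\mathbf x\in\Gamma_N}f_p(\mathbf x)=\sum_{\mathbf m\in\mathbb Z^4}e^{2\pi\sqrt{-1}\sqrt N\,\mathbf m\cdot\mathbf x_N}\,\widehat f_p\big(\sqrt N\,\mathbf m\big).
\end{equation}

\subsection{The leading Fourier coefficient}\label{leading}

\begin{proposition}\label{lead}
We have $\widehat f_0(\mathbf 0)=\frac1{\sqrt{21}},$ and $\widehat f_p(\mathbf 0)=0$ for odd $p.$
\end{proposition}

\begin{proof}
For odd $p$ the function $f_p$ is odd. For $p=0,$ we use the coordinates
$$u=\frac{x_1+x_2}2,\qquad t=x_1-x_2,\qquad y=x_3-u,\qquad z=x_4-u,$$
whose Jacobian has modulus $1.$ In these coordinates,
$$Q=\sqrt3\,(2u^2+t^2+y^2+z^2)-\sqrt{-1}\,t(z-y).$$
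The integral of $e^{-\pi Q}$ over $u$ gives the factor $(2\sqrt3)^{-1/2}.$ The integrals over $y$ and $z$ each give $3^{-1/4}e^{-\pi t^2/(4\sqrt3)}.$ The coefficient of $-\pi t^2$ in the exponent is then $\sqrt3+\frac1{2\sqrt3}=\frac7{2\sqrt3}.$ Hence
$$\widehat f_0(\mathbf 0)=(2\sqrt3)^{-\frac12}\cdot3^{-\frac12}\cdot\Big(\frac7{2\sqrt3}\Big)^{-\frac12}=\frac1{\sqrt{21}}.\qedhere$$
\end{proof}

\subsection{The other Fourier coefficients}\label{other}

\begin{proposition}\label{others}
For all $p$ and $d,$ we have $\sum_{\mathbf m\neq\mathbf 0}\big|\widehat f_p(\sqrt N\,\mathbf m)\big|=O(N^{-d}).$
\end{proposition}

\begin{proof}
The function $\widehat f_p$ is a Schwartz function that does not depend on $N.$ So $|\widehat f_p(\mathbf y)|\leqslant C|\mathbf y|^{-2d-5},$ and $\sum_{\mathbf m\neq\mathbf 0}|\mathbf m|^{-2d-5}$ converges.
\end{proof}

\subsection{The error term}\label{ee}

\begin{proposition}\label{error}
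There is an $\epsilon>0$ such that $\mathcal E_N=O\big(e^{\frac N\pi(4\vt-\epsilon)}\big).$
\end{proposition}

\begin{proof}
By symmetry, it suffices to bound the terms of (\ref{Tab}) for $b\leqslant N-2$ and $b\leqslant a\leqslant2N-2.$ There are $O(N^4)$ of them.

Since $b+1\leqslant N-1,$ the $q$-binomial theorem shows that the coefficient of $z^r$ in $\prod_{k=0}^b(z-q^{-k})$ has modulus $s_{b+1}/(s_rs_{b+1-r}).$ The polynomial $P_i$ is this product times $(z-q^{-i})^{-1},$ and all Taylor coefficients of $(z-q^{-i})^{-1}$ at $0$ have modulus $1.$ Therefore, by Lemma \ref{fact} (1),
$$|p_{ij}|\leqslant\sum_{r=0}^{b+1}\frac{s_{b+1}}{s_r\,s_{b+1-r}}\leqslant N^C\exp\bigg(\frac N\pi\,\Phi\Big(\frac{\pi(b+1)}N\Big)\bigg),$$
where for $0\leqslant t\leqslant\pi$ we put
$$\Phi(t)=\max_{0\leqslant x\leqslant t}\big(\Lambda(x)+\Lambda(t-x)-\Lambda(t)\big).$$
The function $\Phi$ is continuous. By (b), $\Phi(t)\leqslant\vt,$ with equality only at $t=\frac{2\pi}3.$

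By (a) and Lemma \ref{fact} (1), each of $s_j,$ $s_{a-i}$ and $s_{a-j}$ is at most $N^Ce^{\frac{N\vt}{2\pi}}.$ So the $(i,j)$-term of (\ref{Tab}) has modulus at most
$$N^C\exp\bigg(\frac N\pi\Big(\frac{3\vt}2-\Lambda(\theta)+2\Phi(t)\Big)\bigg),\qquad\text{where }\theta=\frac{\pi i}N\ \text{ and }\ t=\frac{\pi(b+1)}N.$$
Because $i\leqslant b,$ the point $(\theta,t)$ lies in the triangle $0\leqslant\theta\leqslant t\leqslant\pi.$ We have $-\Lambda(\theta)+2\Phi(t)\leqslant\frac{5\vt}2,$ with equality only at $(\theta,t)=(\frac{5\pi}6,\frac{2\pi}3).$ This point is outside the triangle. By compactness, there is an $\epsilon>0$ such that $-\Lambda(\theta)+2\Phi(t)\leqslant\frac{5\vt}2-2\epsilon$ on the triangle. Hence $|\mathcal E_N|\leqslant N^Ce^{\frac N\pi(4\vt-2\epsilon)}.$
\end{proof}

\subsection{Proof of Theorem \ref{main2}}\label{pf}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply Proposition \ref{local} with $2d$ in place of $d.$ By (\ref{Poisson}) and Propositions \ref{lead} and \ref{others},
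$$I_N=N^4e^{\frac{4N\vt}\pi}\bigg(\frac1{\sqrt{21}}+\sum_{p=1}^{d-1}\frac{\widehat f_{2p}(\mathbf 0)}{N^p}+O\Big(\frac1{N^d}\Big)\bigg).$$
Since $I_N$ is real, so are the numbers $\kappa_p=\sqrt{21}\,\widehat f_{2p}(\mathbf 0).$ By (\ref{split}) and Proposition \ref{error}, the invariant $\langle4_1\rangle_N^{\fsl_3}$ has the same expansion as $I_N.$ As $\Vol(S^3\setminus4_1)=2\vt,$ this is the statement. Theorem \ref{main} is the case $d=1,$ since $\frac{3^3-3}6=4.$
\end{proof}

\section{Some concrete examples}\label{ex}

We compare the formulas with known cases and record the first values of the invariant.

For $n=2,$ the space $U^-_{k\alpha_1}$ is spanned by $F_1^{(k)},$ and in this basis the two forms are $v^{\frac{k(k+1)}2}/\{k\}!$ and $\qb{\lambda_1}{k}.$ Theorem \ref{trace} becomes
$$J_\lambda(4_1;q)=\sum_{k\geqslant0}\prod_{r=1}^k\{\lambda_1+1-r\}\{\lambda_1+1+r\},$$
which is the formula of \cite{Ha}.

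For the defining representation of $\fsl_3,$ the degrees $0,$ $\alpha_1$ and $\alpha_1+\alpha_2$ contribute $1,$ $\{1\}\{3\}$ and $\{1\}\{5\}.$ Their sum is $q^3-q+1-q^{-1}+q^{-3},$ the $\fsl_3$ specialization of the HOMFLY-PT polynomial of $4_1.$

For small $N,$ Formulas (\ref{Tab}) and (\ref{square}) give the following values.
\begin{center}
\begin{tabular}{c|rrr}
$N$&$I_N$&$\mathcal E_N$&$\langle4_1\rangle_N^{\fsl_3}$\\\hline
$2$&$112$&$9$&$121$\\
$3$&$1944$&$145$&$2089$\\
$4$&$18688$&$869$&$19557$
\end{tabular}
\end{center}

\begin{remark}
The adjoint representation of $\fsl_3$ restricts to $\mathrm{Sym}^2\oplus\mathrm{Sym}^4$ on the principal $\mathrm{SL}_2.$ The twisted Alexander polynomials of $4_1$ for these two summands, divided by $t-1,$ take the values $\pm3$ and $\pm28$ at $t=1$ (see \cite{Go}). Since $3\cdot28=4\cdot21,$ the constant in Theorem \ref{main} appears to be a normalized adjoint Reidemeister torsion of the principal representation. We do not prove this interpretation.
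\end{remark}

\begin{remark}
Theorem \ref{trace} and Proposition \ref{special} hold for every $n.$ The restriction to $n=3$ enters in the inversion of the Lusztig form, which for $\fsl_3$ is an interpolation problem in one variable. For $n\geqslant4$ we have no formula for the inverse that is sharp enough to replace Propositions \ref{Fourier} and \ref{error}.
\end{remark}

\end{document}
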